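# COUNTING VALUES OF PFAFFIANS AND HERMITIAN DETERMINANTS

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
§1 Preliminaries
§2 Averages at highest weight vectors
§3 Averages at real subspaces
§4 The space of lattices
§5 Intermediate groups
§6 An analogue of the quantitative Oppenheim theorem

## Introduction

In this paper $n\ge 3$, and $V$ is one of the real prehomogeneous vector spaces in the following table. We write $N=\dim V$, $\Delta$ for the relative invariant of degree $n$, and $H$ for the identity component of the group preserving $\Delta$.

| Case | $V$ | $\Delta$ | $N$ | $H$, up to isogeny |
|---|---|---|---|---|
| (1) | complex Hermitian $n\times n$ matrices | determinant | $n^2$ | $\mathrm{SL}_n(\mathbb C)$ |
| (2) | real alternating $2n\times 2n$ matrices | Pfaffian | $n(2n-1)$ | $\mathrm{SL}_{2n}(\mathbb R)$ |
| (3) | quaternion Hermitian $n\times n$ matrices | Moore determinant | $n(2n-1)$ | $\mathrm{SL}_n(\mathbb H)$ |
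| (4) | Hermitian $3\times3$ matrices over either real octonion algebra ($n=3$) | Cartan cubic | $27$ | $E_{6(-26)}$, $E_{6(6)}$ |

A lattice $\Lambda\subset V$ is called *irrational* if $\Delta$, written in a basis of $\Lambda$, is not a multiple of a rational form. We count the points of an arbitrary irrational lattice at which $\Delta$ lies in a given interval.

Margulis [15] proved the Oppenheim conjecture on the values of irrational indefinite quadratic forms. Dani and Margulis [3] found the correct lower bound for the number of values in an interval. Eskin, Margulis and Mozes [7] proved the asymptotic formula for every irrational form of signature $(p,q)$ with $p\ge3$, $q\ge1$. In signatures $(2,2)$ and $(2,1)$ the formula can fail, and it was obtained under Diophantine conditions in [8] and [13].

Yukie [21] obtained density theorems in higher degree from prehomogeneous vector spaces. Counting in higher degree is less well understood. Mean square methods treat almost every member of certain families ([1], [12]). The circle method of Birch [2] requires a singular locus of codimension greater than $(n-1)2^n$, whereas the codimension here is $4$, $6$ or $10$. The closest earlier work is that of Kim and Oh [14]. They count values of the determinant of real $n\times n$ matrices on lattices which satisfy a Diophantine condition, in analogy with [8].

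This leaves the question whether the theorem of [7], whose only hypothesis is irrationality, extends to invariants of higher degree. We answer it for the determinant of Hermitian matrices over every real composition algebra. The answer is affirmative in cases (1)–(4). It is negative in the two remaining cases, real symmetric matrices and real square matrices.

As in [21], we start from Ratner's theorem, find the intermediate groups by decomposing a Lie algebra, and exclude the proper ones by a rationality argument. Let $\mathcal X$ be the space of lattices of covolume one in $V$, with its invariant probability measure.

**Theorem (0.1) (Ratner [16], Shah [18, Theorem 1.4])** *Let $H\subset \mathrm{SL}(V)$ be a connected non-compact simple Lie group, and let $\Lambda\in\mathcal X$.*

(1) *We have $\overline{H\Lambda}=F\Lambda$ for a closed connected group $H\subset F\subset\mathrm{SL}(V)$ in which the stabilizer of $\Lambda$ is a lattice.*

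(2) *Suppose $H\Lambda$ is dense. Let $\{a_T\}_{T>0}\subset H$ be a non-trivial $\mathbb R$-diagonalizable one-parameter group, and let $U=\{u\in H\mid a_T^{-1}ua_T\to1 \text{ as } T\to\infty\}$. Then for $\varphi\in C_c(\mathcal X)$ and $\nu\in C_c(U)$,*
$$\lim_{T\to\infty}\int_U\varphi(a_Tu\Lambda)\nu(u)\,du=\int_{\mathcal X}\varphi\int_U\nu .$$

Let $\|\cdot\|$ be any norm on $V$. Let $\omega$ be the measure $|dx/d\Delta|$ on the smooth part of the cone $\Delta=0$, and put $\kappa=\omega(\{\|x\|<1\})$. Our main result is the following.

**Theorem (0.2)** *In cases (1)–(4) we have $0<\kappa<\infty$. For every irrational lattice $\Lambda\subset V$ and all $a<b$,*
$$\#\{x\in\Lambda\mid \|x\|<T,\ a<\Delta(x)<b\}\sim\frac{\kappa\,(b-a)}{\operatorname{covol}(\Lambda)}\,T^{N-n}\qquad(T\to\infty).$$
*The same holds for primitive points, with the right side divided by $\zeta(N)$.*

The proof gives no error term. Its main difficulty is that the counting functions on $\mathcal X$ are unbounded. To control them we need a contraction estimate for subspaces of $V$ of every dimension. We express this estimate as a bound on a log canonical threshold. Semicontinuity then reduces it to subspaces stable under a Borel subgroup, where it is a calculation with weights.

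The bounding of thresholds by degeneration comes from birational geometry ([5], [4]), and Lemma (3.1) uses Galligo's idea of generic initial spaces [10]. The height functions of §4 and the passage from equidistribution to counting follow [7].

In §1, we fix coordinates and prove three lemmas on $H$. In §2, we treat Borel stable subspaces. In §3, we pass to all real subspaces. In §4, we bound a moment of the height function. In §5, we determine the orbit closures. In §6, we prove Theorem (0.2) and show that it fails in the two remaining cases.

## §1 Preliminaries

In each case $V$ is the space of Hermitian $n\times n$ matrices over a composition algebra $\mathbb A$, namely $\mathbb C$, $\mathrm M_2(\mathbb R)$, $\mathbb H$ or an octonion algebra. Put $d=\dim\mathbb A$, so that $N-n=dn(n-1)/2$. Write $V=\bigoplus_{i\le j}V_{ij}$ according to the matrix entries, and let $e_i\in V_{ii}$ be the diagonal matrix units. Let $\mathfrak h$ be the Lie algebra of $H$. We use the following standard facts (see [9], [20]).

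(a) There is a Euclidean norm $|\cdot|$ on $V$ for which the $V_{ij}$ are orthogonal, $|e_i|=1$, and $H$ is closed under transposition. The maximal compact subgroup $K=H\cap\mathrm{SO}(V)$ contains conjugation by $\mathrm{SO}(n)$. So its elements realize all permutations of the $e_i$.

(b) For positive $s_1,\dots,s_n$ with product $1$, the map $g_s$ which multiplies $V_{ij}$ by $(s_is_j)^{-1/2}$ lies in $H$. The non-trivial weights of this torus on $\mathfrak h$ are $(s_i/s_j)^{1/2}$ for $i\ne j$. The corresponding weight space $\mathfrak h_{ij}$ kills $e_l$ for $l\neq i$, and $E\mapsto Ee_i$ maps it bijectively onto $V_{ij}=V_{ji}$.

(c) Write $x=(X,y,z)$, where $X$ is the upper left block of size $n-1$, $y\in\mathbb A^{n-1}$ and $z\in\mathbb R$. Put $(\sigma,y)=\sum\operatorname{Re}(\bar\sigma_iy_i)$. For $\sigma\in\mathbb A^{n-1}$ and $T>0$, the maps
$$u(\sigma)x=\big(X,\ y+X\sigma,\ z+2(\sigma,y)+(\sigma,X\sigma)\big),\qquad a_Tx=(T^{-1}X,\ T^{(n-2)/2}y,\ T^{n-1}z)$$
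lie in $H$, and the $u(\sigma)$ form the group $U$ of Theorem (0.1). We have $\Delta(X,0,z)=\Delta'(X)z$, where $\Delta'$ is the determinant of size $n-1$. The map $L_X:\sigma\mapsto X\sigma$ is invertible if $\Delta'(X)\neq0$.

(d) The pair $(\mathfrak h_{\mathbb C},V_{\mathbb C})$ is $(\mathfrak{sl}_n\oplus\mathfrak{sl}_n,\mathbb C^n\otimes\mathbb C^n)$ in case (1), $(\mathfrak{sl}_{2n},\wedge^2\mathbb C^{2n})$ in cases (2), (3), and $(\mathfrak e_6,\mathbb C^{27})$ in case (4).

**Lemma (1.1)** *For every $x\in V$ there is $k\in K$ with $kx=\sum x_ie_i$ and $|x_1|\ge\dots\ge|x_n|$.*

*Proof.* Let $\xi=\sum\xi_ie_i$, where $\xi_i>0$ and $\xi_j/\xi_i$ is small for $i<j$. By (b), the map
$$E\mapsto(E-{}^tE)\xi=\xi_iEe_i-\xi_j\,{}^tEe_j$$
is a bijection from $\mathfrak h_{ij}$ to $V_{ij}$ for $i<j$. Choose $k$ maximizing $\langle kx,\xi\rangle$. Since $E-{}^tE$ lies in the Lie algebra of $K$, the vector $kx$ is orthogonal to all these $V_{ij}$. So it is diagonal, and we order its entries by (a). □

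We call $\sum x_ie_i$ a *diagonal form* of $x$.

Choose a Cartan decomposition $H=KA^+K$ whose closed chamber $A^+$ contains all $g_s$ with $s_1\ge\dots\ge s_n$. Let $\mathfrak n$ be the sum of the positive root spaces, and let $P$ be the minimal parabolic subgroup opposite to it. Uniformly in $a\in A^+$, the element $apa^{-1}$ is bounded for bounded $p\in P$, and $a^{-1}(\exp E)a$ is bounded for bounded $E\in\mathfrak n$.

We have $H=PK$, and $\exp\mathfrak n$ is an open chart of $P\backslash H$ on which the $K$-invariant measure has a smooth positive density. Likewise $U$ is such a chart of $P_1\backslash H$, where $P_1$ is the parabolic subgroup of elements $p$ for which $a_Tpa_T^{-1}$ is bounded as $T\to\infty$.

Let $|h|$ be the larger of the operator norms of $h$ and $h^{-1}$. Haar measures on compact groups have mass one. For a function $f$ on an $H$-space, put
$$(M_gf)(x)=\int_Kf(gkx)\,dk.$$

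**Lemma (1.2)** *There is a constant $C_0\geq 1$ with the following property. If $f$ is positive, continuous and satisfies $f(hx)\le|h|^{2N}f(x)$ for all $h,x$, then $M_{aa'}f\le C_0M_{a'}(M_af)$ for all $a,a'\in A^+$.*

*Proof.* Fix $x$ and put $F(g)=M_gf(x)$. Then $F$ is bi-$K$-invariant, so $F({}^tg)=F(g)$ by the polar decomposition. Hence both $F(hg)$ and $F(gh)$ are at most $|h|^{2N}F(g)$.

Every $k$ in a fixed neighborhood of $1$ in $K$ has the form $p\exp E$ with $p\in P$ and $E\in\mathfrak n$ bounded. For such $k$,
$$aka'=(apa^{-1})\,aa'\,(a'^{-1}(\exp E)a'),$$
so $F(aka')\gg F(aa')$. Since $M_{a'}(M_af)(x)=\int_KF(aka')\,dk$, the lemma follows. □

**Lemma (1.3)** *There is a constant $C_1$ such that, for $s_1\ge\dots\ge s_n$, the set of $k\in K$ with $|g_skg_s^{-1}|\le C_1$ has measure $\gg D(s)^{-1}$, where*
$$D(s)=\prod_{i<j}(s_i/s_j)^{d/2}=\prod_{i=1}^{n-1}s_i^{d(n-i)}.$$

*Proof.* By (b), the elements $E\in\mathfrak n$ for which $\mathrm{Ad}(g_s)E$ lies in the unit ball form a uniformly bounded set of volume $\asymp D(s)^{-1}$. If $k\in P\exp E$ for such an $E$, then $k=p\exp E$ with $p$ bounded. So $g_skg_s^{-1}$ is bounded. □

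## §2 Averages at highest weight vectors

Let $G\subset\mathrm{SL}(V_{\mathbb C})$ be the connected algebraic group with Lie algebra $\mathfrak h_{\mathbb C}$. Its unitary elements form a maximal compact subgroup $G_u$. We represent a subspace $W$ of dimension $p$ by a decomposable vector $w$ in the $p$-th exterior power.

In §§2, 3 we fix a non-trivial one-parameter group $\lambda(T)$, lying in $A^+$ for $T\ge1$, whose eigenvalues on $V$ are integral powers of $T$.

We first consider any simply connected complex simple group $G'$, with a maximal compact subgroup $G'_u$. All norms are $G'_u$-invariant. Let $\varpi_i$ be the fundamental weights, and let $\iota_i\varpi_i$ be the sum of the roots in the unipotent radical of the $i$-th maximal parabolic subgroup. For a dominant weight $\mu=\sum\mu_i\varpi_i$, put
$$q(\mu)=\sum\mu_i/\iota_i.$$

**Lemma (2.1)** *Let $w$ be a unit highest weight vector of weight $\mu$. Let $\lambda'(T)$ be a non-trivial one-parameter group of positive Hermitian elements of $G'$, and put $J(T)=\int_{G'_u}|\lambda'(T)kw|^{-2}dk$ for $T\ge1$.*

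(1) *If $q(\mu)\le1$, then $J(T)\le1$.*

(2) *If $0<q(\mu)<1$, then $J(T)\ll T^{-\eta}$ for some $\eta>0$.*

*Proof.* We may assume $q=q(\mu)>0$. Let $v_i$ be a unit highest weight vector of weight $\varpi_i$. The Iwasawa decomposition gives $|gw|=\prod|gv_i|^{\mu_i}$.

The Jacobian of $g$ at the point $[kv_i]$ of the flag variety $G'[v_i]$ is $|gkv_i|^{-2\iota_i}$. So this function of $k$ has integral $1$. By Hölder's inequality,
$$\int_{G'_u}|gkw|^{-2/q}dk=\int_{G'_u}\prod_i\big(|gkv_i|^{-2\iota_i}\big)^{\mu_i/(q\iota_i)}dk\le1 .\tag{2.2}$$
This implies (1).

On the irreducible module generated by $w$, the largest eigenvalue of $\lambda'(T)$ is $T^c$ with $c>0$. Let $\pi$ be the projection to its eigenspace. Then $k\mapsto\pi(kw)$ is a non-zero real analytic function on a connected compact manifold. So $|\pi(kw)|^{-\epsilon}$ is integrable for some $0<\epsilon<2$, and
$$\int_{G'_u}|\lambda'(T)kw|^{-\epsilon}dk\ll T^{-c\epsilon}.$$
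If $q<1$, then $\epsilon<2<2/q$, and interpolation with (2.2) gives (2). □

**Definition (2.3)** *A subspace of $V_{\mathbb C}$ is exceptional if we are in case (1) and it has the form $E\otimes\mathbb C^n$ or $\mathbb C^n\otimes E$.*

**Proposition (2.4)** *Let $0\neq W\subsetneq V_{\mathbb C}$ be stable under a Borel subgroup of $G$ and not exceptional. Then for some $\eta>0$,*
$$\int_{G_u}|\lambda(T)kw|^{-2}dk\ll T^{-\eta}.$$

*Proof.* The vector $w$ is a highest weight vector. Its weight $\mu$ is non-zero, because $V_{\mathbb C}$ is irreducible.

Consider cases (2)–(4), and let $\beta^\vee$ be the highest coroot. Then
$$\sum\mu_i\le\langle\mu,\beta^\vee\rangle=\operatorname{tr}(\beta^\vee|_W).$$
The eigenvalues of $\beta^\vee$ on $V_{\mathbb C}$ are $0,\pm1$, so this trace is at most the multiplicity of the eigenvalue $1$. For $\wedge^2\mathbb C^{2n}$ the multiplicity is $2n-2$, while every $\iota_i$ equals $2n$. For $\mathbb C^{27}$ the multiplicity is $6$, while the $\iota_i$ are $12,11,9,7,9,12$. So $0<q(\mu)<1$, and Lemma (2.1) applies.

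In case (1), after a unitary change of bases, $W$ is spanned by the matrix units in a Young diagram. Let its row lengths be $r_1\ge\dots\ge r_n$ and its column lengths $r'_1\ge\dots\ge r'_n$. The integral is a product of two integrals as in Lemma (2.1), with
$$q=(r_1-r_n)/n,\qquad q'=(r_1'-r_n')/n.$$
Both numbers lie in $[0,1]$. Since $\lambda$ is real, it is non-trivial in both factors. So we are done unless $q,q'\in\{0,1\}$.

If $q=1$, then $r_1=n$, hence $r_n'\ge1$ and $q'<1$. Thus in the remaining situation one of $q,q'$ is zero. Then all rows or all columns have the same length, and $W$ is exceptional. □

## §3 Averages at real subspaces

Let $W\subset V$ be a real subspace of dimension $p$, where $0<p<N$.

**Lemma (3.1)** *The closure of $G\cdot W_{\mathbb C}$ in the Grassmann variety contains a subspace which is stable under a Borel subgroup and is not exceptional.*

*Proof.* In cases (2)–(4) this is Borel's fixed point theorem. Consider case (1). The Plücker coordinates are indexed by sets of $p$ positions in an $n\times n$ matrix. Let $\mathcal S$ be the family of sets whose coordinate does not vanish identically on $Gw$. Since $G$ is irreducible, all these coordinates are non-zero at some $w'\in Gw$. Let $W'$ be the corresponding subspace.

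Let $\mathcal C$ be the convex cone of pairs $\gamma=(\xi,\xi')$ of real traceless diagonal matrices with strictly decreasing entries. Give the position $(i,j)$ the weight $\xi_i+\xi'_j$, and call $\gamma$ generic if these $n^2$ weights are distinct.

For generic $\gamma$, go through the positions in order of decreasing weight. Keep a position if its coordinate function on $W'$ is independent of the earlier ones. The resulting set $S(\gamma)$ is the unique member of $\mathcal S$ of greatest total weight. So $\exp(t\gamma)W'$ tends, as $t\to\infty$, to the coordinate subspace $W(\gamma)$ indexed by $S(\gamma)$.

If a positive root vector $E$ did not kill the vector representing $W(\gamma)$, then $Ew'$ would have a component of still greater weight. This is impossible, because $Ew'$ lies in the span of $Gw$. Hence $W(\gamma)$ is stable under the upper triangular Borel subgroup.

Suppose every $W(\gamma)$ is exceptional. Then $p=ln$, and $S(\gamma)$ consists of either the first $l$ rows or the first $l$ columns. Each of these two sets has $l(n-l)\ge2$ elements outside the other, since $n\ge3$.

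Two positions in the same row or column never have equal weight. For any other pair, equality of weights defines a hyperplane, and different pairs define different hyperplanes. So any two generic points of $\mathcal C$ are joined by a path which crosses one hyperplane at a time. A crossing interchanges two adjacent positions in the order, and therefore replaces at most one element of $S(\gamma)$. It follows that $S(\gamma)$ is independent of $\gamma$.

On the other hand, the real structure $x\mapsto{}^t\bar x$ normalizes $G$ and fixes $w$. So $\mathcal S$ is stable under transposition, and $S(\xi',\xi)$ is the transpose of $S(\xi,\xi')$. This is a contradiction. □

We need two known properties of the log canonical threshold. Let $\Psi$ be a non-zero finite list of regular functions on a smooth irreducible complex variety $Z$.

**Theorem (3.2)** *Suppose $|\Psi|^{-2}$ is integrable near a compact set $Z_0\subset Z$.*

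(1) **(Demailly–Kollár)** *If $\Psi$ varies in a finite dimensional space of lists, then $|\Psi'|^{-2}$ is integrable near $Z_0$ for all $\Psi'$ sufficiently close to $\Psi$.*

(2) *If $Z$ and $\Psi$ are defined over $\mathbb R$, then $|\Psi|^{-1}$ is integrable on $Z(\mathbb R)$ near each real point of $Z_0$.*

On a log resolution, $|\Psi|$ and the Jacobian are locally comparable to monomials $\prod|t_i|^{a_i}$ and $\prod|t_i|^{b_i}$. The hypothesis says that $a_i<b_i+1$ for all divisors meeting the inverse image of $Z_0$. In particular the threshold of $\Psi$ along $Z_0$ is strictly greater than $1$, and (1) is its lower semicontinuity [5, Main Theorem 0.2]. For (2), take the resolution over $\mathbb R$. The real integral is then locally $\int\prod|t_i|^{b_i-a_i}dt$, which converges (see also [17]).

**Proposition (3.3)** *Put $I_w(T)=\int_K|\lambda(T)kw|^{-1}dk$. Let $I(T)$ be the supremum of $I_w(T)$ over unit decomposable vectors $w\in\wedge^pV$. Then $I(T)\to0$ as $T\to\infty$.*

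*Proof.* For $v\in\wedge^pV_{\mathbb C}$, let $v_j$ be the component on which $\lambda(T)$ acts by $T^j$. Let $m\ge1$ be the largest exponent occurring in $\wedge^pV_{\mathbb C}$.

Define a list $\Psi_v$ of functions of $(h,\zeta)\in G\times\mathbb C^m$ as follows. For each $j$, take all products of a coordinate of $(hv)_j$ with a monomial of degree $m-j$ in $\zeta$. This list depends linearly on $v$, and
$$|\Psi_v(h,\zeta)|\asymp T^{-m}|\lambda(T)hv|,\qquad T=1/|\zeta|.$$
Polar coordinates give
$$\int_{\zeta\in\mathbb C^m,\ |\zeta|<1/T_0}|\Psi_v|^{-2}d\zeta\asymp\int_{T_0}^\infty|\lambda(T)hv|^{-2}\frac{dT}T,\tag{3.4}$$
$$\int_{\zeta\in\mathbb R^m,\ |\zeta|<1/T_0}|\Psi_v|^{-1}d\zeta\asymp\int_{T_0}^\infty|\lambda(T)hv|^{-1}\frac{dT}T.\tag{3.5}$$
Also, for $g$ in a bounded subset of the complexification $P_{\mathbb C}$ and for $|\zeta|\le1$,
$$|\Psi_v(gh,\zeta)|\asymp|\Psi_v(h,\zeta)|.\tag{3.6}$$

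Fix a real $w$. Let $w_0$ represent the subspace given by Lemma (3.1), and let $B$ be a Borel subgroup stabilizing that subspace. We have $G=G_uB$, and $B$ acts on $w_0$ by a character. So Proposition (2.4) and (3.4) show that $|\Psi_{w_0}|^{-2}$ is integrable near $G_u\times\{0\}$.

There are scalar multiples $v$ of vectors in $Gw$ arbitrarily close to $w_0$. By Theorem (3.2)(1), for one of them $|\Psi_v|^{-2}$ is integrable near $G_u\times\{0\}$. By (3.6) and $G=P_{\mathbb C}G_u$, it is integrable near every point of $G\times\{0\}$. This last property is unchanged when $v$ is scaled or moved by $G$. So it holds for $w$.

Now apply Theorem (3.2)(2) to $\Psi_w$. The group $H$ is open in $G(\mathbb R)$ and equals $PK$. So (3.5) and (3.6) give
$$\int_1^\infty I_w(T)\,\frac{dT}T<\infty .$$
In particular, $C_0I_w(T')<\frac12$ for some $T'\ge2$. This is an open condition on $w$. By compactness, finitely many values $T_1,\dots,T_r\geq2$ serve for all unit decomposable $w$.

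Lemma (1.2), applied to $f(w)=|w|^{-1}$, gives
$$I_w(T)\le C_0I_w(T_i)I(T/T_i)\qquad(T\ge T_i).$$
Hence $I(T)\le\frac12\max_iI(T/T_i)$ for $T\ge\max T_i$. Since $I$ is bounded on $[1,\max T_i]$, iteration proves the proposition. □

## §4 The space of lattices

For $\Lambda\in\mathcal X$, let $\alpha_p(\Lambda)$ be the reciprocal of the least covolume of a subgroup of rank $p$. Put $\alpha_0=1$ and $\alpha=\max_p\alpha_p$. Note that $\alpha_N=1$. The number of points of $\Lambda$ in a fixed ball is $O(\alpha(\Lambda))$ [7, Lemma 3.1].

**Theorem (4.1)** *There are $\theta>1$ and $C>0$ such that, for all $g\in H$ and $\Lambda\in\mathcal X$,*
$$\int_K\alpha(gk\Lambda)^\theta\,dk\le C\alpha(\Lambda)^\theta .$$

*Proof.* Put $\delta=1/(4C_0)$. Each edge of $A^+$ is traced by a group $\lambda$ as in §2. By Proposition (3.3), we can choose elements $b_1,\dots,b_r\ne1$, one on each edge, such that
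$$\sup_w\int_K|b_lkw|^{-\theta}dk<\delta\tag{4.2}$$
for $\theta=1$. Here $w$ runs over the unit decomposable vectors of all degrees $0<p<N$. By continuity, (4.2) holds for some $1<\theta\le2$, which we fix.

Let $R=\max|b_l|^N$ and $0<p<N$. Let $L\subset\Lambda$ be a subgroup attaining $\alpha_p(\Lambda)$. Suppose every other primitive subgroup of rank $p$ has covolume greater than $R^2/\alpha_p(\Lambda)$. Then $b_lkL$ attains $\alpha_p(b_lk\Lambda)$ for all $k$, and (4.2) applies.

Otherwise let $L'$ be another primitive subgroup of rank $p$, of covolume at most $R^2/\alpha_p(\Lambda)$. The inequality
$$\operatorname{covol}(L\cap L')\operatorname{covol}(L+L')\le\operatorname{covol}(L)\operatorname{covol}(L')$$
gives $\alpha_p^2\le R^2\alpha_{p-j}\alpha_{p+j}$ at $\Lambda$ for some $j\ge1$. Also $\alpha_p(b_lk\Lambda)\le R\alpha_p(\Lambda)$. So in both situations,
$$M_{b_l}\alpha_p^\theta\le\delta\alpha_p^\theta+R^{2\theta}\max_{1\le j\le\min(p,N-p)}(\alpha_{p-j}\alpha_{p+j})^{\theta/2}.$$

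Put $f=\sum_{p=0}^N\epsilon^{p(N-p)}\alpha_p^\theta$. The value of $p(N-p)$ exceeds the mean of its values at $p\pm j$ by $j^2$. So, for small $\epsilon>0$,
$$M_{b_l}f\le(\delta+N\epsilon R^{2\theta})f+2\le\frac f{2C_0}+2 .$$
The function $f$ satisfies the hypothesis of Lemma (1.2). Therefore
$$M_{b_la}f\le\tfrac12M_af+2C_0\qquad(a\in A^+).$$
By induction, $M_af\le f+4C_0$ whenever $a$ is a product of the $b_l$. Every element of $A^+$ is such a product times a bounded element. Since $f\asymp\alpha^\theta$ and $H=KA^+K$, the theorem follows. □

## §5 Intermediate groups

We follow the method of [21, §§5, 6]. In our cases the list of intermediate groups is short.

**Lemma (5.1)** *If $H\subset F\subset\mathrm{SL}(V)$ is a closed connected subgroup, then $F=H$ or $F=\mathrm{SL}(V)$.*

*Proof.* As an $\mathfrak h_{\mathbb C}$-module, $\mathfrak{sl}(V_{\mathbb C})=\mathfrak h_{\mathbb C}\oplus\mathfrak m$ with $\mathfrak m$ irreducible. In case (1), $\mathfrak m=\mathfrak{sl}_n\otimes\mathfrak{sl}_n$. In cases (2), (3), it has highest weight $\varpi_2+\varpi_{2n-2}$. In case (4), it is the last summand of $27\otimes27^*=1\oplus78\oplus650$. The complexified Lie algebra of $F$ is a submodule containing $\mathfrak h_{\mathbb C}$, so the lemma follows. □

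**Proposition (5.2)** *If $\Lambda\in\mathcal X$ is irrational, then $H\Lambda$ is dense in $\mathcal X$.*

*Proof.* Suppose not. By Theorem (0.1)(1) and Lemma (5.1), the stabilizer $\Gamma$ of $\Lambda$ in $H$ is a lattice in $H$. By Borel's density theorem, $\Gamma$ and $H$ fix the same forms of degree $n$. Since $\mathbb R^\times H$ has an open orbit in $V$, these are the multiples of $\Delta$.

In a basis of $\Lambda$, the group $\Gamma$ consists of integral matrices. So the line $\mathbb R\Delta$ is defined over $\mathbb Q$, which is a contradiction. □

For $f\in C_c(V)$, put $\hat f(\Lambda)=\sum_{0\ne x\in\Lambda}f(x)$.

**Proposition (5.3)** *If $\Lambda\in\mathcal X$ is irrational and $\nu\in C_c(\mathbb A^{n-1})$, then*
$$\lim_{T\to\infty}\int\hat f(a_Tu(\sigma)\Lambda)\nu(\sigma)\,d\sigma=\int_Vf\,dx\int\nu\,d\sigma .$$
*If the sum defining $\hat f$ is restricted to primitive points, the limit is divided by $\zeta(N)$.*

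*Proof.* For bounded $\sigma$ we have $u(\sigma)=pk$ with $k\in K$ and $p\in P_1$ bounded. Then $\alpha(a_Tu(\sigma)\Lambda)\asymp\alpha(a_Tk\Lambda)$ for $T\ge1$. By the comparison of measures in §1 and Theorem (4.1),
$$\sup_{T\ge1}\int\alpha(a_Tu(\sigma)\Lambda)^\theta|\nu(\sigma)|\,d\sigma<\infty .$$

The function $\hat f$ is continuous and is $O(\alpha)$. So the part of the integral where $\alpha>R$ is $O(R^{1-\theta})$, uniformly in $T$. The sets $\{\alpha\le R\}$ are compact. We may therefore apply Theorem (0.1)(2) to continuous truncations of $\hat f$ and let $R\to\infty$. Siegel's formula [19] gives $\int_{\mathcal X}\hat f=\int_Vf$, with the factor $1/\zeta(N)$ for primitive points. □

## §6 An analogue of the quantitative Oppenheim theorem

By homogeneity it is enough to consider $\Lambda\in\mathcal X$. We define measures on $V\times\mathbb R$ by
$$m_T=T^{n-N}\sum_{x\in\Lambda}\delta_{(x/T,\ \Delta(x))}.$$
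Let $\mathcal O=\{(X,y,z)\in V\mid\Delta'(X)\ne0\}$.

**Lemma (6.1)** *If $\Lambda$ is irrational, then $m_T\to\omega\otimes dt$ vaguely on $\mathcal O\times\mathbb R$.*

*Proof.* For $x\in\mathcal O$, put $\sigma_x=-L_X^{-1}y$. By (c), the functions $X$, $\sigma=\sigma_x$ and $t=\Delta(x)$ are coordinates on $\mathcal O$. With suitably normalized Lebesgue measures,
$$dx=j(X)\,dX\,d\sigma\,dt,\qquad\omega=j(X)\,dX\,d\sigma,\qquad j(X)=|\det L_X|/|\Delta'(X)|.$$
The point $a_Tu(\sigma)x$ has coordinates $(X/T,\ T^{n/2}(\sigma_x-\sigma),\ \Delta(x))$.

Take non-negative functions $\varphi\in C_c(\{\Delta'\neq0\})$, $\psi\in C_c(\mathbb R)$ and $\nu,\rho\in C_c(\mathbb A^{n-1})$, with $\int\rho=1$. Put $f(x)=\varphi(X)\rho(\sigma_x)\psi(\Delta(x))$ on $\mathcal O$, and extend $f$ by zero. Then $f\in C_c(V)$. Since $d(n-1)n/2=N-n$,
$$\int f(a_Tu(\sigma)x)\nu(\sigma)\,d\sigma=T^{n-N}\varphi(X/T)\,\nu_T(\sigma_x)\,\psi(\Delta(x)),$$
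where $\nu_T(\sigma)=\int\nu(\sigma-T^{-n/2}\tau)\rho(\tau)\,d\tau$. Summing over $x$ and using Proposition (5.3), we get
$$T^{n-N}\sum_{x\in\Lambda\cap\mathcal O}\varphi(X/T)\nu_T(\sigma_x)\psi(\Delta(x))\longrightarrow\int\varphi\nu\,d\omega\int\psi\,dt .\tag{6.2}$$

The functions $\nu_T$ tend uniformly to $\nu$ and are supported in a fixed compact set. Applying (6.2) also to a function equal to $1$ near that set, we see that $\nu_T$ may be replaced by $\nu$. Linear combinations of the products $\varphi\nu\psi$ approximate all compactly supported continuous functions of $(X,\sigma,t)$. Finally, $x/T$ has coordinates $(X/T,\sigma_x,T^{-n}\Delta(x))$, and the last of these tends to $0$ uniformly for bounded $\Delta(x)$. The lemma follows. □

We next bound the contribution near the singular points of the cone. Here we need Theorem (4.1) in directions other than $a_T$.

**Lemma (6.3)** *Let $\Lambda\in\mathcal X$, $R\ge1$, $0<\epsilon\le1$ and $T\ge1/\epsilon$. Consider the points $x\in\Lambda$ with $|x|\le RT$ and $|\Delta(x)|\le R^n$ which have a diagonal form with $|x_{n-1}|\le\epsilon RT$. Their number is $O_{\Lambda,R}(\epsilon^dT^{N-n})$.*

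*Proof.* Let $k_xx=\sum x_ie_i$ be such a diagonal form. We have $\prod|x_i/R|\le1$. So there is $0<\delta\le1$ for which the numbers $s_i=\max(|x_i|/R,\delta)$ have product $1$. They satisfy
$$T\ge s_1\ge\dots\ge s_n,\qquad s_{n-1}\le\epsilon T.$$

Divide the points $x$ into classes according to the dyadic intervals containing $s_1,\dots,s_{n-1}$. In each class fix the tuple $s$ of one member. Then $|g_sk_xx|\ll R$ for all $x$ in the class.

By Lemma (1.3), each such $x$ satisfies $|g_skx|\ll R$ on a set of $k$ of measure $\gg D(s)^{-1}$. So by Theorem (4.1), the size of the class is
$$\ll_R D(s)\int_K\alpha(g_sk\Lambda)\,dk\ll_{\Lambda}\prod_{i=1}^{n-1}s_i^{d(n-i)}.$$
All the exponents are positive, their sum is $N-n$, and the last one is $d$. Summing the geometric series proves the lemma. □

*Proof of Theorem (0.2).* For $k\in K$ the lattice $k\Lambda$ is irrational, and $\omega$ is $K$-invariant. So Lemma (6.1) and a partition of unity give $m_T\to\omega\otimes dt$ vaguely on $K\mathcal O\times\mathbb R$.

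A point outside $K\mathcal O$ has a diagonal form with $x_{n-1}=x_n=0$, and is therefore a singular point of the cone. Thus $\omega$ is carried by $K\mathcal O$. Lemma (6.3) with $\epsilon=1$ shows that the $m_T$ are uniformly bounded on bounded sets. Hence $\kappa<\infty$, and clearly $\kappa>0$.

The points with $|x|\le R$ which have a diagonal form with $|x_{n-1}|\ge\epsilon R$ form a compact subset of $K\mathcal O$. By Lemma (6.3), the product of the rest of this ball with $[-R^n,R^n]$ has $m_T$-measure $O(\epsilon^d)$ for large $T$. Letting $\epsilon\to0$, we obtain vague convergence on all of $V\times\mathbb R$.

Since $\omega$ is locally finite and homogeneous, it gives measure zero to $\{\|x\|=1\}$. Therefore
$$m_T\big(\{\|x\|<1\}\times(a,b)\big)\longrightarrow\kappa(b-a).$$
The proof for primitive points is the same, using the last statement of Proposition (5.3). □

Finally we consider the two remaining composition algebras, $\mathbb R$ and $\mathbb R\oplus\mathbb R$. The argument is the usual category argument for signatures $(2,1)$ and $(2,2)$ (compare [7]).

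**Proposition (6.4)** *Let $V$ be the space of real symmetric $n\times n$ matrices or of all real $n\times n$ matrices, with $N=\dim V$ and $\Delta=\det$. There are irrational lattices $\Lambda\subset V$ such that*
$$\limsup_{T\to\infty}\,T^{n-N}\,\#\{x\in\Lambda\mid\|x\|<T,\ 0<|\Delta(x)|<1\}=\infty .$$

*Proof.* Let $\mathcal U_j$ be the set of lattices, of any covolume, for which the quantity after the $\limsup$ exceeds $j$ for some $T>j$. This set is open.

By [6] and [11], the number of singular integral matrices in $V$ of norm less than $T$ is $\gg T^{N-n}\log T$. The same bound then holds for any lattice $\Lambda_0$ commensurable with the integral matrices, and these lattices are dense. Choose $T>j$ such that $\Lambda_0$ has more than $jT^{N-n}$ non-zero singular points of norm less than $T$. A generic small deformation of $\Lambda_0$ makes $\Delta$ small and non-zero at all these points. So $\mathcal U_j$ is dense.

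For independent $x,y\in V$, the ratio $\Delta(gx)/\Delta(gy)$ is a non-constant rational function of $g\in\mathrm{GL}(V)$. So the lattices which are not irrational form a meagre set. By Baire's theorem, $\bigcap_j\mathcal U_j$ contains irrational lattices. □
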